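\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{questionA}{Jordan--H\"older Question for Calabi--Yau components}
\newtheorem*{questionB}{Relation Question for semiorthogonal decompositions}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
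\newcommand{\Mot}{\mathsf{Mot}}
\newcommand{\GG}{\mathsf{G}}
\newcommand{\Ph}{\mathsf{Ph}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Fun}{\mathsf{Fun}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Jordan--H\"older Question for Calabi--Yau components]{A negative answer to Jordan--H\"older Question for Calabi--Yau components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct categories having two semiorthogonal decompositions into elliptic curves (or K3 surfaces) and a phantom, with no curve (or surface) in common. We also determine all the relations which semiorthogonal decompositions impose on smooth and proper categories modulo phantoms.
\end{abstract}

\maketitle

\section*{\bf Introduction}

Semiorthogonal decompositions are the usual way to cut a derived category into simpler pieces. Unless we say otherwise, a \emph{category} is a smooth and proper dg category over $\CC$ which is pretriangulated and idempotent complete. The basic example is the bounded derived category $D^b(X)$ of a smooth projective variety $X$. A \emph{semiorthogonal decomposition} $\cT=\la\cA_1,\dots,\cA_n\ra$ is a sequence of admissible subcategories, its \emph{components}, such that
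\begin{itemize}
  \item[(D1)] there are no nonzero morphisms from $\cA_j$ to $\cA_i$ for $j>i$, and
  \item[(D2)] $\cA_1,\dots,\cA_n$ generate $\cT$ as a triangulated category.
\end{itemize}

Kuznetsov proposed to use the indecomposable components of $D^b(X)$ as obstructions to the rationality of $X$, see \cite{Ku2016}. This calls for a Jordan--H\"older property, saying that they do not depend on the decomposition. The property fails in general. One counter-example is due to Bondal \cite{Ku2013}, and another lives on the Godeaux surface \cite{BGS2014}. Bondal's example is an exceptional module, over an algebra with three simple modules, which belongs to no longer exceptional sequence. Liu and Zhou \cite{LZ2023} represented this module by an arc on a torus, computed its reduction, and proved that it is not even a summand of a silting complex. Halpern-Leistner \cite{HL2023} suggested allowing only components which carry a stability condition, and Haiden and Wu \cite{HW2025} refuted this version by regrading the same algebra. Further counter-examples were obtained by Alexeev and Kuznetsov \cite{AK2025} by gluing two curves.

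In these counter-examples, one of the two decompositions has an exotic component. So it is natural to allow only the following two kinds of components.
\begin{itemize}
  \item[(CY)] \emph{Calabi--Yau components}: categories $D^b(X)$, where $X$ is a connected smooth projective variety with trivial canonical bundle.
  \item[(P)] \emph{Phantoms}: categories $\cP$ whose identity functor has class zero in the Grothendieck group of endofunctors of $\cP$.
\end{itemize}
The first kind is indecomposable \cite{Br1999}, and it includes the K3 surfaces which occur in the rationality problem for cubic fourfolds. The second kind consists of the zero category and the universal phantoms of \cite{GO2013}, and is invisible to $K$-theory and Hochschild homology. Krah \cite{Kr2024} found a nonzero phantom in a category with a full exceptional sequence, so phantoms have to be ignored when decompositions are compared.

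Let $\GG$ be the abelian group generated by the equivalence classes of categories, with a relation $[\cT]=[\cA]+[\cB]$ for each decomposition $\cT=\la\cA,\cB\ra$. It was introduced by Bondal, Larsen and Lunts \cite{BLL2004}, and it coincides with To\"en's secondary Grothendieck group \cite{Ta2016}. Let $\Ph\subset\GG$ be the subgroup generated by the phantoms. We formulate what the above works leave open as two questions.

\begin{questionA}
Suppose that all components of two decompositions of a category are of kind (CY) or (P). Are the components of kind (CY) the same, up to order and equivalence?
\end{questionA}

\begin{questionB}
When do two categories have the same class in $\GG/\Ph$?
\end{questionB}

We answer both. Let $E=\CC/\ZZ[\sqrt{-5}]$ and $E'=\CC/\mathfrak{a}$, where $\mathfrak{a}$ is the ideal $(2,1+\sqrt{-5})$. These elliptic curves are not derived equivalent.

\begin{theorem}\label{main}
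There are a category $\cT$ and phantoms $\cP,\cP'$ such that
\begin{align*}
\cT&=\la D^b(E),D^b(E),D^b(E),D^b(E),\cP\ra\\
   &=\la D^b(E'),D^b(E'),D^b(E'),D^b(E'),\cP'\ra.
\end{align*}
There are also K3 surfaces $S_1,S_2,S_3,S_6$, no two of them derived equivalent, another category $\cT$ and phantoms $\cP,\cP'$ such that
\begin{align*}
\cT&=\la D^b(S_2),D^b(S_3),D^b(S_2),D^b(S_3),\cP\ra\\
   &=\la D^b(S_1),D^b(S_6),D^b(S_1),D^b(S_6),\cP'\ra.
\end{align*}
In both cases $\cT$ is admissible in the derived category of a smooth projective variety.
\end{theorem}

Denote by $\Mot$ the additive category with one object $U(\cA)$ for each category $\cA$, in which the morphisms $U(\cA)\to U(\cB)$ form the Grothendieck group of functors $\cA\to\cB$. The object $U(\cA)$ is the integral noncommutative motive of $\cA$, see \cite{Ta2015}. Passing to right adjoints gives an operation $g\mapsto g^\dagger$ on the morphisms of $\Mot$.

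\begin{theorem}\label{relations}
We have $[\cA]=[\cB]$ in $\GG/\Ph$ if and only if there are a category $\cN$ and an isomorphism $g\colon U(\cB\oplus\cN)\to U(\cA\oplus\cN)$ such that the automorphism $g^\dagger g$ has class zero in $K_1(\Mot)$.
\end{theorem}

So, modulo phantoms, the only additive invariants of a category are its motive and a discriminant. Our last theorem involves no phantoms.

\begin{theorem}\label{components}
Let $\cA\neq0$. A category $\cB$ is admissible in a category of the form $\la\cA,\dots,\cA\ra$ if and only if $U(\cB)$ is a retract of $U(\cA)^{\oplus n}$ for some $n$.
\end{theorem}

For instance, $D^b(E')$ is admissible in a category glued from copies of $D^b(E)$ alone.

Our starting point is the object studied in \cite{LZ2023}, together with its reduction. In that example the gluing cancels the self-extensions of a module, and the reduction multiplies an Euler form by an elementary matrix (see Example~\ref{ex:LZ}). We obtain both effects with a whole category in place of a single object.

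Let us indicate the limits of these results. We do not know whether the phantoms can be removed from Theorem~\ref{main}, nor whether $\Ph=0$. We have no control on the dimension of the ambient variety, so we draw no conclusion about the rationality of cubic fourfolds.

\section{A motivic model of decompositions}

Functors are dg quasi-functors. The complexes $\Hom(x,y)$, fibres, pushouts and cartesian squares are understood in the derived sense, and $\Hom^*(x,y)$ is the cohomology of $\Hom(x,y)$. We write $\cA\oplus\cB$ for the orthogonal sum. We use the following standard facts, see \cite{To2007,TV2007,Or2016} and \cite[Section~4]{KL2015}.
\begin{itemize}
  \item[(F1)] The functors $\cA\to\cB$ form the category $\Fun(\cA,\cB)$ of perfect bimodules. It is the thick closure of the functors $\Hom(a,-)\otimes b$. For smooth projective $X,Y$, we have $\Fun(D^b(X),D^b(Y))=D^b(X\times Y)$.
  \item[(F2)] Every $F\colon\cA\to\cB$ has a left adjoint $F^L$ and a right adjoint $F^R$. The assignment $F\mapsto F^R$ is an exact anti-equivalence, and $F^{RR}\cong\mathbb{S}_\cB F\mathbb{S}_\cA^{-1}$, where $\mathbb{S}$ denotes the Serre functor. The image of a fully faithful functor is admissible, and its orthogonals are smooth and proper.
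  \item[(F3)] For $\Theta\colon\cA_2\to\cA_1$, the triples $x=(a_1,a_2,\psi\colon a_1\to\Theta a_2)$ form a category, the \emph{gluing along $\Theta$}, in which
  \begin{equation}\label{eq:hom}
  \Hom(x,x')=\fib\big(\Hom(a_1,a_1')\oplus\Hom(a_2,a_2')\to\Hom(a_1,\Theta a_2')\big).
  \end{equation}
  The map is $(f,v)\mapsto\psi'f-\Theta(v)\psi$. The triples $(a_1,0,0)$ and $(0,a_2,0)$ give a decomposition $\la\cA_1,\cA_2\ra$. A functor into the gluing is a triple $(G_1,G_2,G_1\to\Theta G_2)$.
\end{itemize}

We rely on three further results.

\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}
  \item \cite[Theorem~2.1]{Th1997} Let $\mathsf{D}$ be a strictly full triangulated subcategory of an essentially small triangulated category $\mathsf{T}$, such that every object of $\mathsf{T}$ is a summand of an object of $\mathsf{D}$. Then $\mathsf{D}$ contains every object whose class in $K_0(\mathsf{T})$ is zero.
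  \item \cite{Kr2024} The derived category of the blow-up of $\mathbb{P}^2$ at ten general points has an admissible subcategory $\cP_0$ which is a nonzero phantom.
  \item \cite[Theorem~4.15]{Or2016} If each component of a decomposition of $\cT$ is admissible in the derived category of some smooth projective variety, then so is $\cT$.
\end{enumerate}
\end{theorem}

Every morphism of $\Mot$ is the class $[F]$ of a functor. By (F2), the operation $[F]^\dagger=[F^R]$ is well defined, additive and bijective, and $(gh)^\dagger=h^\dagger g^\dagger$. On a matrix of morphisms between orthogonal sums, it transposes the matrix and acts on each entry. We call $g$ an \emph{isometry} if $g^\dagger g=1$. The class of a fully faithful functor is an isometry.

Let $\cT=\la\cA_1,\cA_2\ra$. We write $i_1,i_2$ for the inclusions and $p_1=i_1^L$, $p_2=i_2^R$ for the projections, and we use the same letters for their classes. The triangle $i_2p_2\to\id\to i_1p_1$ shows that $e=(i_1,i_2)\colon U(\cA_1\oplus\cA_2)\to U(\cT)$ is an isomorphism, with inverse given by $p_1,p_2$. By (D1),
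\begin{equation}\label{eq:form}
e^\dagger e=\begin{pmatrix}1&m\\0&1\end{pmatrix},\qquad m=i_1^\dagger i_2.
\end{equation}
For the gluing along $\Theta$ we have $m=-[\Theta]$, by \eqref{eq:hom}. Thus \emph{every} morphism $m\colon U(\cA_2)\to U(\cA_1)$ occurs for some $\cT$. Note also that $\cP$ is a phantom if and only if $U(\cP)=0$. So a category glued from phantoms is a phantom.

\begin{example}\label{ex:LZ}
The algebra $\Lambda$ of \cite{LZ2023} has arrows $x_1,y_1\colon1\to2$ and $x_2,y_2\colon2\to3$, with relations $x_1x_2=y_1y_2=0$. Let $P(i)$ be its indecomposable projective modules. Its derived category is $\la\cA_1,\cA_2\ra$, where $\cA_1\simeq D^b(\mathbb{P}^1)$ is generated by $P(2),P(3)$, and $\cA_2$ is generated by $P(1)$. We have $i_1^RP(1)=x_1\Lambda\oplus y_1\Lambda$. The two summands correspond to distinct points of $\mathbb{P}^1$, so their classes $x,z$ satisfy $z^\dagger x=0$, and $m=x+z$.

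The arc $\widetilde\gamma$ of \cite{LZ2023} corresponds to the module $P(1)/y_1\Lambda$, whose class is
\[\gamma=i_2-i_1z.\]
This module is exceptional, although $y_1\Lambda$ has a self-extension. Its reduction has the motive of $\mathbb{P}^1$, with the Euler form multiplied by $1+xz^\dagger$. Lemma~\ref{lem:handle} carries out this calculation in general.
\end{example}

The next two examples provide the motives needed for Theorem~\ref{main}.

\begin{example}\label{ex:curves}
We claim that $U(D^b(E))^{\oplus2}\cong U(D^b(E'))^{\oplus2}$.

The ideal $\mathfrak{a}$ is not principal. So $E\not\cong E'$, and therefore $D^b(E)\not\simeq D^b(E')$, see \cite[Chapter~5]{Hu2006}. On the other hand $\mathfrak{a}^2=(2)$, so $\mathfrak{a}\oplus\mathfrak{a}$ is a free $\ZZ[\sqrt{-5}]$-module by Steinitz's theorem. Hence $E\times E\cong E'\times E'$.

Let $C,C'$ be elliptic curves. A class in $K_0(C\times C')$ acts on cohomology through its Chern character, compatibly with composition. This gives a map
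\[K_0(C\times C')\to\operatorname{Hom}\big(H^{\rm ev}(C,\ZZ),H^{\rm ev}(C',\ZZ)\big)\oplus\operatorname{Hom}_{\rm Hodge}\big(H^1(C,\ZZ),H^1(C',\ZZ)\big).\]
It takes integral values because the intersection form of $C\times C'$ is even. It is surjective: box products give the first summand, and line bundles then give the second, by the Lefschetz theorem on $(1,1)$-classes. Its kernel is generated by differences of points and by the classes $[L]-[\cO]$ with $L\in\operatorname{Pic}^0(C\times C')$. Hence it is generated by products $a\boxtimes b$ in which $a$ or $b$ has zero Chern character. We have $(a'\boxtimes b')\circ(a\boxtimes b)=\chi(b\otimes a')\,a\boxtimes b'$, so any composition of three such products is zero.

Now combine the Hodge isomorphism $H^1(E,\ZZ)^{\oplus2}\cong H^1(E',\ZZ)^{\oplus2}$ with any isomorphism of the even parts. Lift the result and its inverse to morphisms $g,g'$ of $\Mot$. Then $gg'-1$ and $g'g-1$ are nilpotent, so $g$ is invertible.
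\end{example}

\begin{example}\label{ex:K3}
Let $S$ be a projective K3 surface of Picard number at least $12$, with transcendental lattice $T(S)$. In $\operatorname{Br}(S)=\operatorname{Hom}(T(S),\QQ/\ZZ)$, choose $\alpha_2,\alpha_3$ of orders $2,3$, and put $\alpha_1=0$ and $\alpha_6=\alpha_2+\alpha_3$. By \cite[Section~7]{HS2005}, the twisted category $D^b(S,\alpha_n)$ is Fourier--Mukai equivalent to $D^b(S_n)$ for some K3 surface $S_n$, and $T(S_n)\cong\ker\alpha_n$. The discriminant of this lattice is $n^2$ times that of $T(S)$. So no two of $S_1,S_2,S_3,S_6$ are derived equivalent. We claim that
\[U(D^b(S_2))\oplus U(D^b(S_3))\cong U(D^b(S_1))\oplus U(D^b(S_6)).\]
The analogue for central simple algebras is due to Tabuada and Van den Bergh \cite{TVdB2016}.

There are vector bundles $V$ and $W$, twisted by $\alpha_2$ and $\alpha_3$, whose ranks are powers of $2$ and of $3$ respectively. Indeed, they exist at the generic point, and their reflexive extensions to the smooth surface $S$ are locally free. Classes of rank zero in $K_0(S)$ are nilpotent. So there are $a,b\in K_0(S)$ with $aVV^\vee+bWW^\vee=1$. The required isomorphism and its inverse are given by tensoring with the matrices
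\[\begin{pmatrix}aV^\vee&bW^\vee\\-W&V\end{pmatrix}\quad\text{and}\quad\begin{pmatrix}V&-bW^\vee\\W&aV^\vee\end{pmatrix}.\]
\end{example}

In both examples the Serre functors are shifts. So Theorem~\ref{main} follows from these examples, Theorem~\ref{thm:known}~(2) and (3), and the next proposition, whose proof closes Section~\ref{sec:class}.

\begin{proposition}\label{prop:main}
Suppose that $U(\cA)\cong U(\cB)$, and that the Serre functors of $\cA$ and $\cB$ are both the shift $[d]$. Then there is a category
\[\cT=\la\cA,\cA,\cP\ra=\la\cB,\cB,\cP'\ra,\]
where $\cP$ is glued from copies of $\cP_0$ and $\cP'$ is a phantom.
\end{proposition}

There are two steps. We first show that every isometry is induced by a fully faithful functor, once some phantoms have been glued to its target (Proposition~\ref{prop:isometry}). We then glue two copies of $\cA$, and two copies of $\cB$, so that the resulting motives are isometric.

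\begin{remark}
The closest earlier result known to us was announced by Efimov \cite{Ef}: a category whose diagonal has a class in the image of $K_0\otimes K_0$, for instance a phantom, embeds in a category with a full exceptional sequence. This is the case of Theorem~\ref{components} in which $\cA$ is the derived category of a point. Treating the class of the diagonal as the only obstruction is his idea. Lemma~\ref{lem:retract} extends the cancellation behind Bondal's object, and behind the exotic exceptional object of \cite{AK2025}, from objects to categories. Lemma~\ref{lem:handle} should be compared with Orlov's realization of the matrices in $\mathrm{SL}_n(\ZZ)$ as Euler forms of twisted tensor products \cite{Or2023}. Our proofs do not depend on these results.
\end{remark}

\begin{remark}
By Theorem~\ref{components} and Theorem~\ref{thm:known}~(3), a category is admissible in the derived category of some smooth projective variety if and only if its motive is a retract of the motive of some smooth projective variety.
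\end{remark}

\section{Factorizations}

If two functors factor through given categories, then the fibre of any morphism between them factors through a gluing of these categories.

\begin{lemma}\label{lem:fibre}
For $j=1,2$, let $G_j\colon\cB\to\cC_j$ and $H_j\colon\cC_j\to\cB'$ be functors, and let $\nu\colon H_1G_1\to H_2G_2$ be a morphism. Then there are a category $\cC=\la\cC_1,\cC_2\ra$ and functors $G\colon\cB\to\cC$, $H\colon\cC\to\cB'$ such that
\[HG\cong\fib\nu,\qquad[G]=i_1[G_1]+i_2[G_2],\qquad[H]=[H_1]p_1-[H_2]p_2.\]
\end{lemma}

\begin{proof}
Let $R=G_2^R$, with unit $\eta\colon\id\to RG_2$ and counit $\varepsilon\colon G_2R\to\id$. Let $\cC$ be the gluing along $\Theta=G_1R$, and put $G=(G_1,G_2,G_1\eta)$. Put
\[\theta=H_2\varepsilon\circ\nu R\colon H_1\Theta\to H_2.\]
Let $H$ be the fibre of the composition $H_1p_1\to H_1\Theta p_2\to H_2p_2$. Here the first arrow comes from the third entry of a triple, and the second is $\theta p_2$. Then $HG$ is the fibre of
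\[\theta G_2\circ H_1G_1\eta=H_2(\varepsilon G_2\circ G_2\eta)\circ\nu=\nu.\]
The formula for $[H]$ holds by construction. The one for $[G]$ follows from $p_jG=G_j$.
\end{proof}

By iterating this construction, we can turn an equality of classes into an isomorphism of functors.

\begin{lemma}\label{lem:factor}
Let $\cQ$ be a nonzero category. Let $G_0\colon\cB\to\cA$, $H_0\colon\cA\to\cB'$ and $F\colon\cB\to\cB'$ satisfy $[F]=[H_0G_0]$. Then there are a category $\cC=\la\cA,\cQ,\dots,\cQ\ra$ and functors $G\colon\cB\to\cC$, $H\colon\cC\to\cB'$ such that
\[HG\cong F,\qquad[G]=[iG_0],\qquad[H]=[H_0i^L],\]
where $i\colon\cA\to\cC$ is the inclusion.
\end{lemma}

\begin{proof}
Call a functor $\cB\to\cB'$ \emph{negligible} if it is isomorphic to $H'G'$, where $G'\colon\cB\to\cQ$ and $H'\colon\cQ\to\cB'$ both have class zero. Shifts of negligible functors are negligible. So their iterated extensions form a triangulated subcategory $\mathsf{D}$ of $\Fun(\cB,\cB')$.

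Take a nonzero object $q_0\in\cQ$ and put $q=q_0\oplus q_0[1]$. For $b\in\cB$ and $b'\in\cB'$, the functors $G'=\Hom(b,-)\otimes q$ and $H'=\Hom(q,-)\otimes b'$ have class zero. Their composition $\Hom(b,-)\otimes\Hom(q,q)\otimes b'$ has $\Hom(b,-)\otimes b'$ as a summand. By (F1), every functor is therefore a summand of an object of $\mathsf{D}$. By Theorem~\ref{thm:known}~(1), the functor $Z=H_0G_0\oplus F[1]$ lies in $\mathsf{D}$.

Now $F$ is the fibre of the inclusion $F_0:=H_0G_0\to Z$. Choose a triangle $Z'\to Z\to K_1$, where $K_1$ is negligible and $Z'$ is an extension of fewer negligible functors than $Z$. Put $F_1=\fib(F_0\to K_1)$. By the octahedral axiom, $F$ is the fibre of a morphism $F_1\to Z'$. Continuing in this way, we get functors $F_0,F_1,\dots,F_n\cong F$ with $F_j=\fib(F_{j-1}\to K_j)$ and $K_j$ negligible.

Apply Lemma~\ref{lem:fibre} to these $n$ morphisms in turn. Each step glues one copy of $\cQ$ on the right. At each step $[G_2]=0$ and $[H_2]=0$, so $[G]$ is replaced with $i_1[G]$, and $[H]$ with $[H]p_1$. This gives the stated formulas.
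\end{proof}

The following lemma turns a retract into an admissible subcategory. The functor $J$ in it measures the unwanted morphisms between objects in the image of $G$, and the gluing cancels exactly these.

\begin{lemma}\label{lem:retract}
Let $G\colon\cB\to\cC$ and $H\colon\cC\to\cB$ be functors with an isomorphism $HG\cong\id$. Let $\tau\colon G\to H^R$ be the adjoint morphism, and put $J=\fib\tau$. Suppose that $J\cong\Phi K$ for some functors $K\colon\cB\to\cD$ and $\Phi\colon\cD\to\cC$. Then there are a category $\la\cC,\cD\ra$ and a fully faithful functor $\widetilde G\colon\cB\to\la\cC,\cD\ra$ with $p_1\widetilde G=G$ and $p_2\widetilde G=K$.
\end{lemma}

\begin{proof}
Let $R=K^R$, with unit $\eta$ and counit $\varepsilon$, and identify $J$ with $\Phi K$. Define $\Theta\colon\cD\to\cC$ to be the pushout of
\[GR\longleftarrow JR=\Phi KR\xrightarrow{\ \Phi\varepsilon\ }\Phi.\]
Parallel arrows in a pushout square have the same cone. So there is a triangle $\Phi\to\Theta\xrightarrow{\rho}H^RR$, and we get morphisms of fibre sequences
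\[\begin{CD}
J@>>>G@>{\tau}>>H^R\\
@V{J\eta}VV@VV{G\eta}V@VV{H^R\eta}V\\
JRK@>>>GRK@>>>H^RRK\\
@V{\Phi\varepsilon K}VV@VVV@|\\
\Phi K@>>>\Theta K@>{\rho K}>>H^RRK.
\end{CD}\]
Let $\psi\colon G\to\Theta K$ be the composition in the middle column. We take the gluing along $\Theta$, and put $\widetilde G=(G,K,\psi)$.

The composition in the left column is the identity. Hence the square formed by $\tau$, $\psi$, $H^R\eta$ and $\rho K$ is cartesian. Fix $b,b'\in\cB$. Since $HG\cong\id$, the map $w\mapsto H^R(w)\tau_b$ is an isomorphism $\Hom(b,y)\to\Hom(Gb,H^Ry)$ for every $y\in\cB$. Evaluate the cartesian square at $b'$, apply $\Hom(Gb,-)$ and take cohomology. Using this isomorphism and the adjunction between $K$ and $R$, we obtain a commutative square
\begin{equation}\label{eq:square}
\begin{CD}
\Hom^*(Gb,Gb')@>{h}>>\Hom^*(b,b')\\
@V{\alpha}VV@VV{K}V\\
\Hom^*(Gb,\Theta Kb')@>{r}>>\Hom^*(Kb,Kb').
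\end{CD}
\end{equation}
Here $\alpha(f)=\psi_{b'}f$, and $h(G(w))=w$ by the naturality of $\tau$.

For $v\in\Hom^*(Kb,Kb')$, put $\beta(v)=\Theta(v)\psi_b$. We have
\[\rho_{Kb'}\,\Theta(v)\,\psi_b=H^RR(v)\,\rho_{Kb}\,\psi_b=H^R\big(R(v)\eta_b\big)\,\tau_b,\]
which means that $r\beta(v)=v$. In particular $r$ is surjective. So the Mayer--Vietoris sequence of the cartesian square breaks into short exact sequences, and \eqref{eq:square} is a pullback of graded vector spaces. It follows that $(\alpha,h)$ is injective and that $\alpha(\ker h)=\ker r$.

Since $\Hom^*(Gb,\Theta Kb')=\ker r\oplus\operatorname{im}\beta$, the map $(f,v)\mapsto\alpha(f)-\beta(v)$ is surjective. Then \eqref{eq:hom} gives
\[\Hom^*(\widetilde Gb,\widetilde Gb')=\{(f,v)\mid\alpha(f)=\beta(v)\}.\]
The map $(f,v)\mapsto h(f)$ is a left inverse of the map $w\mapsto(G(w),K(w))$ induced by $\widetilde G$. It remains to see that this left inverse is injective. If $h(f)=0$, then
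\[v=r\beta(v)=r\alpha(f)=K(h(f))=0.\]
Hence $\alpha(f)=0$, and $f=0$ by the injectivity of $(\alpha,h)$. So $\widetilde G$ is fully faithful.
\end{proof}

\section{Classification of categories up to phantoms}\label{sec:class}

We begin by realizing isometries.

\begin{proposition}\label{prop:isometry}
Let $\cQ$ be a nonzero category and $g\colon U(\cB)\to U(\cA)$ an isometry. Then there are a category $\cT=\la\cA,\cQ,\dots,\cQ\ra$ and a fully faithful functor $\cB\to\cT$ whose class is the composition of $g$ with the inclusion of $\cA$.
\end{proposition}

\begin{proof}
Write $g=[G_0]$ and put $H_0=G_0^L$. Then $[H_0G_0]^\dagger=g^\dagger g=1=1^\dagger$, so $[H_0G_0]=1$. Apply Lemma~\ref{lem:factor} with $F=\id_\cB$. We get $\cC=\la\cA,\cQ,\dots,\cQ\ra$ and functors $G,H$ with
\[HG\cong\id_\cB,\qquad[G]=[iG_0],\qquad[H]=[G_0^Li^L].\]
Thus $[H^R]=[iG_0]=[G]$, and the functor $J=\fib(G\to H^R)$ has class zero.

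Apply Lemma~\ref{lem:factor} again, with $F=J$ and with the zero category in place of $\cA$. We get a factorization $J\cong\Phi K$ through a category $\cD=\la\cQ,\dots,\cQ\ra$, with $[K]=0$. Lemma~\ref{lem:retract} now gives a fully faithful functor from $\cB$ to $\cT=\la\cC,\cD\ra$. Its class is $i_1[G]+i_2[K]=i_1[iG_0]$.
\end{proof}

\begin{corollary}\label{cor:phantom}
The following are equivalent.
\begin{enumerate}
  \item There is an invertible isometry $U(\cB)\to U(\cA)$.
  \item There is a category $\cT=\la\cA,\cP\ra=\la\cB,\cP'\ra$, where $\cP$ and $\cP'$ are phantoms.
\end{enumerate}
In this case $\cP$ can be chosen to be glued from copies of $\cP_0$.
\end{corollary}

\begin{proof}
Assume (1), and apply Proposition~\ref{prop:isometry} with $\cQ=\cP_0$. The inclusion $U(\cA)\to U(\cT)$ is invertible, hence so is the inclusion $U(\cB)\to U(\cT)$. Therefore the left orthogonal $\cP'$ of $\cB$ has zero motive. Conversely, in (2) the inclusions of $U(\cA)$ and $U(\cB)$ in $U(\cT)$ are invertible isometries, and such morphisms are closed under inverses and compositions.
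\end{proof}

\begin{proof}[Proof of Theorem~\ref{components}]
The condition is necessary, because a decomposition of a category gives a direct sum decomposition of its motive. Conversely, put $\cA'=\cA^{\oplus n}$, and let $s\colon U(\cB)\to U(\cA')$ and $r\colon U(\cA')\to U(\cB)$ satisfy $rs=1$. Take a gluing $\la\cA',\cA'\ra$ with
\[m=r^\dagger(1-2s^\dagger s)r\]
in \eqref{eq:form}, and put $g=i_1s+i_2s$. Then $g^\dagger g=2s^\dagger s+s^\dagger ms=1$. Apply Proposition~\ref{prop:isometry} to $g$, with $\cQ=\cA$.
\end{proof}

A \emph{transvection} of $U(\cT)$ is an automorphism $1+xy$, where $x\colon U(\cN)\to U(\cT)$ and $y\colon U(\cT)\to U(\cN)$ satisfy $yx=0$ for some category $\cN$. Elementary block matrices are transvections, and so are their conjugates by isomorphisms. The next lemma is the general form of the reduction in Example~\ref{ex:LZ}.

\begin{lemma}\label{lem:handle}
Let $t$ be a transvection of $U(\cT)$. Then there are a category $\cT'$ with $[\cT']=[\cT]$ in $\GG/\Ph$ and an isomorphism $e\colon U(\cT)\to U(\cT')$ with $e^\dagger e=t$.
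\end{lemma}

\begin{proof}
Since $\dagger$ is bijective, we can write $t=1+xz^\dagger$ with $x,z\colon U(\cN)\to U(\cT)$ and $z^\dagger x=0$. Take a gluing $\cC=\la\cT,\cN\ra$ with $m=x+z$, and put $\gamma=i_2-i_1z$. By \eqref{eq:form},
\[i_1^\dagger\gamma=x,\qquad\gamma^\dagger i_1=-z^\dagger,\qquad\gamma^\dagger\gamma=1-z^\dagger x=1.\]
By Proposition~\ref{prop:isometry}, there is a fully faithful functor from $\cN$ to a category $\cC'=\la\cC,\cP_0,\dots,\cP_0\ra$ whose class is $\gamma$. Here we identify $U(\cC)$ with $U(\cC')$. This does not affect the above formulas, because the inclusion is an invertible isometry.

Let $\cT'$ be the right orthogonal of this copy of $\cN$, and $j$ its inclusion. Then $\cC'=\la\cT',\cN\ra$, so $[\cT']+[\cN]=[\cT]+[\cN]$ in $\GG/\Ph$. We have $jj^L=1-\gamma\gamma^\dagger$, and $j^L$ is a cokernel of $\gamma$ in $\Mot$. Since $(i_1,\gamma)\colon U(\cT)\oplus U(\cN)\to U(\cC')$ is invertible, so is $e=j^Li_1$. Finally, using $j^\dagger j=1$ and $\gamma^\dagger(1-\gamma\gamma^\dagger)=0$, we get
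\begin{align*}
e^\dagger e=(je)^\dagger(je)&=i_1^\dagger(1-\gamma^{\dagger\dagger}\gamma^\dagger)(1-\gamma\gamma^\dagger)i_1\\
&=i_1^\dagger(1-\gamma\gamma^\dagger)i_1=1+xz^\dagger.\qedhere
\end{align*}
\end{proof}

Recall that $K_1(\Mot)$ is generated by the isomorphism classes of automorphisms in $\Mot$, with relations $[ab]=[a]+[b]$ and $[a\oplus b]=[a]+[b]$. By Whitehead's lemma, $[a]=0$ if and only if $a\oplus1_{U(\cN)}$ is a product of elementary block matrices for some $\cN$, see \cite[Chapter~VII]{Ba1968}.

\begin{proof}[Proof of Theorem~\ref{relations}]
For an isomorphism $g$ in $\Mot$, put $\delta(g)=[g^\dagger g]\in K_1(\Mot)$. Write $\cA\sim\cB$ if the condition in the theorem holds.

We first prove that the condition is necessary. The identity
\[(gh)^\dagger gh=(h^\dagger h)\cdot h^{-1}(g^\dagger g)h\]
gives $\delta(gh)=\delta(g)+\delta(h)$. Moreover $\delta(g\oplus h)=\delta(g)+\delta(h)$, and $\delta$ vanishes on the classes of equivalences. So $\sim$ is an equivalence relation compatible with $\oplus$. By its definition, the resulting commutative monoid is cancellative, and hence embeds in its group completion. Every phantom is related to $0$, and $\la\cA_1,\cA_2\ra\sim\cA_1\oplus\cA_2$ by \eqref{eq:form}. So there is a homomorphism from $\GG/\Ph$ to this group completion, sending each category to its class. Thus $[\cA]=[\cB]$ implies $\cA\sim\cB$.

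Conversely, assume $\cA\sim\cB$. After adding the same orthogonal summand to $\cA$ and $\cB$, we have an isomorphism $g\colon U(\cB)\to U(\cA)$ such that $g^\dagger g=t_1\cdots t_n$ is a product of transvections. We construct categories $\cT_k$ and isomorphisms $e_k\colon U(\cB)\to U(\cT_k)$ with
\[[\cT_k]=[\cB]\ \text{ in }\GG/\Ph,\qquad e_k^\dagger e_k=t_1\cdots t_k.\]
Put $\cT_0=\cB$ and $e_0=1$. Given $\cT_k$, apply Lemma~\ref{lem:handle} to the transvection $e_kt_{k+1}e_k^{-1}$. We get $\cT_{k+1}$ and $e$, and we put $e_{k+1}=ee_k$. Then $e_{k+1}^\dagger e_{k+1}=e_k^\dagger e_kt_{k+1}$, which completes the induction. Now $ge_n^{-1}\colon U(\cT_n)\to U(\cA)$ is an invertible isometry. By Corollary~\ref{cor:phantom}, we have $[\cA]=[\cT_n]=[\cB]$ in $\GG/\Ph$.
\end{proof}

Only the proposition behind Theorem~\ref{main} is left. Under its hypothesis, doubling removes the discriminant, and no auxiliary category $\cN$ is needed.

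\begin{proof}[Proof of Proposition~\ref{prop:main}]
Let $g\colon U(\cB)\to U(\cA)$ be an isomorphism, and put $u=g^\dagger g$. Both Serre functors have class $(-1)^d$, so $g^{\dagger\dagger}=g$ by (F2). Hence $u^\dagger=u$, and $\dagger$ fixes every element of the commutative ring $\ZZ[u,u^{-1}]$ of endomorphisms of $U(\cB)$.

Since $g$ and $g^\dagger$ are invertible, there is a gluing $\cA'=\la\cA,\cA\ra$ whose morphism $m$ in \eqref{eq:form} satisfies $g^\dagger mgu^{-1}=1-u-u^{-1}$. Consider the isomorphism
\[f=(i_1g,\ i_2gu^{-1})\colon U(\cB\oplus\cB)\to U(\cA').\]
We have
\[f^\dagger f=\begin{pmatrix}u&1-u-u^{-1}\\0&u^{-1}\end{pmatrix}.\]
The matrix
\[h=\begin{pmatrix}1&-u^{-1}\\1&1-u^{-1}\end{pmatrix}\]
has determinant $1$, and $h^\dagger$ is its transpose. Multiplying out, we find
\[(fh)^\dagger fh=\begin{pmatrix}1&1-u-u^{-1}\\0&1\end{pmatrix}.\]
By \eqref{eq:form}, the right-hand side equals $e^\dagger e$ for some gluing $\cB'=\la\cB,\cB\ra$ and its isomorphism $e\colon U(\cB\oplus\cB)\to U(\cB')$. So $fhe^{-1}\colon U(\cB')\to U(\cA')$ is an invertible isometry. Corollary~\ref{cor:phantom}, applied to $\cA'$ and $\cB'$, gives the two decompositions.
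\end{proof}

\begin{thebibliography}{99}

\bibitem{AK2025} V.~Alexeev and A.~Kuznetsov, Augmentations, reduced ideal point gluings and compact type degenerations of curves, arXiv:2509.12429.

\bibitem{Ba1968} H.~Bass, \emph{Algebraic $K$-theory}, W.~A.~Benjamin, 1968.

\bibitem{BGS2014} C.~B\"ohning, H.-C.~Graf von Bothmer and P.~Sosna, On the Jordan--H\"older property for geometric derived categories, \emph{Adv. Math.} 256 (2014).

\bibitem{BLL2004} A.~Bondal, M.~Larsen and V.~Lunts, Grothendieck ring of pretriangulated categories, \emph{Int. Math. Res. Not.} (2004).

\bibitem{Br1999} T.~Bridgeland, Equivalences of triangulated categories and Fourier--Mukai transforms, \emph{Bull. London Math. Soc.} 31 (1999).

\bibitem{Ef} A.~I.~Efimov, Wall finiteness obstruction for DG categories, announced in lectures.

\bibitem{GO2013} S.~Gorchinskiy and D.~Orlov, Geometric phantom categories, \emph{Publ. Math. IH\'ES} 117 (2013).

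\bibitem{HW2025} F.~Haiden and D.~Wu, A counterexample to the Jordan--H\"older property for polarizable semiorthogonal decompositions, arXiv:2502.12075.

\bibitem{HL2023} D.~Halpern-Leistner, The noncommutative minimal model program, arXiv preprint, 2023.

\bibitem{Hu2006} D.~Huybrechts, \emph{Fourier--Mukai transforms in algebraic geometry}, Oxford University Press, 2006.

\bibitem{HS2005} D.~Huybrechts and P.~Stellari, Equivalences of twisted K3 surfaces, \emph{Math. Ann.} 332 (2005).

\bibitem{Kr2024} J.~Krah, A phantom on a rational surface, \emph{Invent. Math.} 235 (2024).

\bibitem{Ku2013} A.~Kuznetsov, A simple counterexample to the Jordan--H\"older property for derived categories, arXiv:1304.0903.

\bibitem{Ku2016} A.~Kuznetsov, Derived categories view on rationality problems, in \emph{Rationality problems in algebraic geometry}, Lecture Notes in Math. 2172, Springer, 2016.

\bibitem{KL2015} A.~Kuznetsov and V.~Lunts, Categorical resolutions of irrational singularities, \emph{Int. Math. Res. Not.} (2015).

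\bibitem{LZ2023} Y.-Z.~Liu and Y.~Zhou, A negative answer to Complement Question for presilting complexes, arXiv preprint, 2023.

\bibitem{Or2016} D.~Orlov, Smooth and proper noncommutative schemes and gluing of DG categories, \emph{Adv. Math.} 302 (2016).

\bibitem{Or2023} D.~Orlov, Smooth DG algebras and twisted tensor product, \emph{Russian Math. Surveys} 78 (2023).

\bibitem{Ta2015} G.~Tabuada, \emph{Noncommutative motives}, University Lecture Series 63, Amer. Math. Soc., 2015.

\bibitem{Ta2016} G.~Tabuada, A note on secondary $K$-theory, \emph{Algebra Number Theory} 10 (2016).

\bibitem{TVdB2016} G.~Tabuada and M.~Van den Bergh, Noncommutative motives of separable algebras, \emph{Adv. Math.} 303 (2016).

\bibitem{Th1997} R.~W.~Thomason, The classification of triangulated subcategories, \emph{Compositio Math.} 105 (1997).

\bibitem{To2007} B.~To\"en, The homotopy theory of dg-categories and derived Morita theory, \emph{Invent. Math.} 167 (2007).

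\bibitem{TV2007} B.~To\"en and M.~Vaqui\'e, Moduli of objects in dg-categories, \emph{Ann. Sci. \'Ecole Norm. Sup.} 40 (2007).

\end{thebibliography}

\end{document}
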